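\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HS}{\mathfrak{I}_2}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[A priori estimates for NV]{A priori estimates and global solutions for the Novikov--Veselov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions to the Novikov--Veselov equation stay bounded in $H^s$ for every subcritical $s>-1$, on the plane and on every flat torus. The data may be large. We assume that the energy parameter lies below the spectrum of the initial Schr\"odinger operator on the plane, and below the top of its first band on the torus. Global well-posedness follows, and an explicit periodic blow-up solution shows that the threshold cannot be raised. The estimates come from the perturbation determinant at real and complex quasimomenta.
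\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Novikov--Veselov equation (\emph{NV}) at energy $E\in\R$,
\begin{equation}
\label{eq:NV}
\left\{\begin{array}{rl}
\partial_t q &= 8(\partial^3+\dbar^3)q+2\partial\big((q-E)w\big)+2\dbar\big((q-E)\bar w\big),\\
\dbar w&=-3\partial q,\qquad (t,x)\in\R\times\K,\\
q(0)&=q_0\in H^s(\K;\R).
\end{array}\right.
\end{equation}
Here $\K$ is the plane $\R^2$ or a torus $\R^2/\Lambda$ with an arbitrary lattice $\Lambda$, and $\partial=\frac12(\partial_1-i\partial_2)$. On the torus $w$ is taken with mean zero. Veselov--Novikov \cite{VN} introduced \eqref{eq:NV} in their study of periodic Schr\"odinger operators. For functions of $x_1$ alone it reduces to the KdV equation.

Our goal is the estimate
\begin{equation*}
\sup_{t\in\R}\|q(t)\|_{H^s}<\infty,\qquad s>-1,
\end{equation*}
\emph{for large data and without spatial weights}, which turns local solutions into global ones. For $E=0$, local well-posedness on the plane was obtained by Angelopoulos \cite{Ang} for $s>1/2$ and by Adams--Gr\"unrock \cite{AG} for $s>-3/4$. The latter work also covers data with mean zero on the square torus for $s>-1/5$. Kazeykina--Mu\~noz \cite{KM1,KM2} treated $E\neq0$ on the plane for $s>1/2$. The scaling
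\begin{equation}
\label{eq:Scaling}
q(t,x)\to\lambda^2q(\lambda^3t,\lambda x),\qquad E\to\lambda^2E
\end{equation}
shows that $s=-1$ is critical.

The obstacle to a global theory is that the classical conserved quantities, like $\int q\,dx$ and $\int qw\,dx$, control no norm. Some restriction on the data is needed, too: Taimanov--Tsarev \cite{TT} found smooth decaying solutions with $E=0$ which blow up in finite time.

The known global results use that \eqref{eq:NV} is associated, through a Manakov triple \cite{Man}, with the operator
\begin{equation*}
L=-\Delta+q-E.
\end{equation*}
For $E=0$ on the plane, global existence was conjectured to hold if $L\geq0$ initially (cf.\ \cite{CMMPSS}). Perry \cite{Perry} and Music--Perry \cite{MP} proved this in weighted spaces by inverse scattering. Nachman--Perry--Tataru \cite{NPT} reached the critical space $\dot H^{-1}+L^1$ for data in the range of the Miura map. For $E\neq0$, inverse scattering yields global solutions for small, rapidly decaying data \cite{Nov}. For $E<0$ it also yields the solutions generated by nonsingular scattering data of any size, by the work of Grinevich--Novikov \cite{GN} on energies below the ground state; see the survey \cite{Gri}. In the periodic case there are the finite-gap solutions of \cite{VN} and the spectral theory of Krichever \cite{Kri} and Feldman--Kn\"orrer--Trubowitz \cite{FKT}. As far as we know, global well-posedness in $H^s(\K)$ has remained open on tori and for $E<0$ on the plane, even for small data.

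In one dimension, Killip--Vi\c{s}an--Zhang \cite{KVZ} obtained conserved quantities at low regularity from the power series of a perturbation determinant; see also Koch--Tataru \cite{KT}. We follow the form which Klaus--Schippa \cite{KS} gave this argument for the derivative NLS. They differentiate the series term by term, sum it by smallness of the critical norm, and build subcritical norms from the quadratic term at dyadic values of the spectral parameter. Whether such arguments extend to two dimensions was raised as a question in \cite{HST}.

We apply this scheme to
\begin{equation}
\label{eq:IntroDet}
{\det}_2\Big(1+\big((-i\nabla+k)^2-E\big)^{-1}q\Big),\qquad k\in\C^2.
\end{equation}
The size condition is replaced by a spectral one. Let
\begin{equation*}
\lambda_*(q)=\sup_{k\in\R^2}\,\inf\operatorname{spec}_{L^2(\K)}\big((-i\nabla+k)^2+q\big).
\end{equation*}
On the plane, $\lambda_*(q)\leq0$ is the bottom of the spectrum of $-\Delta+q$. On the torus it is the \emph{top of the first band}. We write $\mathcal S$ for the Schwartz class on the plane and for $C^\infty$ on the torus.

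\begin{theorem}
\label{thm:APriori}
Let $s>-1$ and $R,\varepsilon>0$. There is $C=C(\K,E,s,R,\varepsilon)$ with the following property. Let $I\ni0$ be an interval, and let $q\in C(I;H^\infty(\K))$ be a real solution to \eqref{eq:NV} with $q_0\in\mathcal S$, $\|q_0\|_{H^s}\leq R$, and $\lambda_*(q_0)\geq E+\varepsilon$. Then
\begin{equation*}
\sup_{t\in I}\|q(t)\|_{H^s}\leq C.
\end{equation*}
\end{theorem}

\begin{theorem}
\label{thm:Global}
Consider one of the following settings:
\begin{itemize}
\item[(i)] $\K$ is the plane or any flat torus, and $s>2$;
\item[(ii)] $\K=\R^2$ and $s>1/2$;
\item[(iii)] $\K=\R^2/(2\pi\Z)^2$, $E=0$, the data have mean zero, and $s>-1/5$.
\end{itemize}
Then \eqref{eq:NV} is globally well-posed on the open set of real $q_0\in H^s$ with $\lambda_*(q_0)>E$, and each of these solutions is bounded in $H^s$ uniformly in $t\in\R$.
\end{theorem}

The condition $\lambda_*(q_0)>E$ cannot be relaxed to $\lambda_*(q_0)>E-\varepsilon$ for any $\varepsilon>0$:

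\begin{theorem}
\label{thm:BlowUp}
Let $e_j=(\cos\frac{2\pi j}3,\sin\frac{2\pi j}3)$, and let $\K$ be the torus whose dual lattice is generated by $2e_1,2e_2$. Let $U(x)=\sum_{j=1}^3\sin(2e_j\cdot x)$ and $T=\frac1{48}\min U$. Then
\begin{equation*}
q(t,x)=-2\Delta\log\big(U(x)-48t\big),\qquad t<T,
\end{equation*}
is a smooth solution to \eqref{eq:NV} with $E=4/3$, and $\|q(t)\|_{L^\infty}\to\infty$ as $t\uparrow T$. As $t\to-\infty$, we have $q(t)\to0$ in $C^\infty$ and $\lambda_*(q(t))\to E$.
\end{theorem}

\begin{remark}
On a torus, the hypothesis holds for all bounded $q_0$ with $L\geq0$. Indeed, by the ground state representation the lowest eigenvalue at a quasimomentum outside the dual lattice is strictly larger than the one at $k=0$. So Theorem \ref{thm:Global} contains the periodic version of the conjecture mentioned above. At $E=0$ it also covers all small data, whatever the sign of $L$.

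We do not treat the endpoint $\lambda_*(q_0)=E$, and we prove sharpness only on the torus of Theorem \ref{thm:BlowUp}. The restrictions on $s$ in Theorem \ref{thm:Global} stem from the local theory alone.
\end{remark}

Two observations let us pass to two dimensions and to large data. Firstly, at a real $k$ where $L$ is positive, the logarithm of \eqref{eq:IntroDet} is coercive without any smallness. The norm it controls is stronger than $H^{-1}$ by a logarithm, and this gain substitutes for the small critical norm in \cite{KS}. Secondly, we use the large complex quasimomenta of Faddeev \cite{Fad} as spectral parameter. After averaging over their direction, every term of the series contains two high frequencies, up to negligible errors. Thus all $s>-1$ are handled at once. Averaging over such quasimomenta was used by Haberman--Tataru \cite{HT} in Calder\'on's problem to gain decay; here it also produces a cancellation. The solution in Theorem \ref{thm:BlowUp} is a periodic counterpart of the Moutard construction in \cite{TT}.

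\medskip

\textit{Outline of the paper.} Section \ref{sec:Prelim} fixes notation and contains the local theory for smooth data. In Section \ref{sec:Det} we prove that the determinant is conserved and deduce the logarithmic bound. Section \ref{sec:Sobolev} deals with the averaged series and proves Theorem \ref{thm:APriori}. Theorems \ref{thm:Global} and \ref{thm:BlowUp} are proved in Section \ref{sec:Global}.

\section{Preliminaries}
\label{sec:Prelim}
We identify $\xi\in\R^2$ with $\xi_1+i\xi_2\in\C$. The product $\zeta\cdot\zeta'$ on $\C^2$ is bilinear. On the plane, $\Gamma$ denotes $\R^2$ with Lebesgue measure. On the torus, $\Gamma=\{\xi:\xi\cdot\Lambda\subseteq2\pi\Z\}$, and $d\xi$ is counting measure multiplied by the covolume of $\Gamma$. In both cases
\begin{equation*}
\hat f(\xi)=\frac1{(2\pi)^2}\int_\K f(x)e^{-ix\cdot\xi}dx,\qquad f(x)=\int_\Gamma\hat f(\xi)e^{ix\cdot\xi}d\xi,\qquad\widehat{fg}=\hat f*\hat g.
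\end{equation*}
Let $\langle\xi\rangle=1+|\xi|$ and $\|f\|_{H^s}=\|\langle\xi\rangle^s\hat f\|_{L^2(\Gamma)}$. We put $[\xi]=|\xi|$ on the plane and $[\xi]=\langle\xi\rangle$ on the torus. By $P_{\leq N}$ and $P_{>N}$ we mean sharp frequency cutoffs. The space $\mathcal A\supseteq\mathcal S$ consists of the functions with $\langle\xi\rangle^n\hat f\in L^\infty$ for all $n$.

For $N\geq1$ and $n\in\N_0$ set
\begin{equation*}
Z_{N,n}(f)=\int_\Gamma\Big(\frac{\langle\xi\rangle}{N+|\xi|}\Big)^n\,\frac{\log(2+|\xi|/N)}{(N+|\xi|)^2}\,|\hat f(\xi)|^2d\xi,\qquad Z_N=Z_{N,0}.
\end{equation*}
If $s>-1$ and $\vartheta=\min(1,s+1)$, then $\log(2+r)\lesssim(1+r)^\vartheta$ gives
\begin{equation}
\label{eq:ZSmall}
Z_N(f)\lesssim_sN^{-\vartheta}\|f\|_{H^s}^2.
\end{equation}
The weight in $Z_N$ arises from the elementary estimate, uniform in $k\in\R^2$,
\begin{equation}
\label{eq:Bubble}
\int_{k+\Gamma}\frac{d\nu}{(N^2+|\nu|^2)(N^2+|\nu+\xi|^2)}\sim\frac{\log(2+|\xi|/N)}{(N+|\xi|)^2}.
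\end{equation}
On the torus the sum is comparable to the integral over $\R^2$, since the integrand varies by a bounded factor on each lattice cell.

We write $\|\cdot\|$ for the operator norm and $\HS$ for the Hilbert--Schmidt class. The following facts can be found in \cite[Chapters~2, 3, 9]{Simon}. The trace of a product of at least two operators in $\HS$ is the cyclic integral of their kernels. It is bounded by the $\HS$-norms of any two factors times the operator norms of the others. If $A\in\HS$ has eigenvalues $a_j$, then $\det_2(1+A)=\prod_j(1+a_j)e^{-a_j}$. This is an entire function on $\HS$, and
\begin{equation}
\label{eq:Series}
{\det}_2(1+A)=\exp\Big(-\sum_{l\geq2}\frac{(-1)^l}l\tr A^l\Big)\qquad\text{if }\|A\|<1.
\end{equation}

Next, we put the spectral hypothesis into quantitative form. Let $H_k=(-i\nabla+k)^2$.

\begin{lemma}
\label{lem:Positivity}
Let $s>-1$, and let $q_0$ be real with $\|q_0\|_{H^s}\leq R$ and $\lambda_*(q_0)\geq E+\varepsilon$. There are $c=c(\K,E,s,R,\varepsilon)\in(0,1)$ and $k_0\in\R^2$ such that
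\begin{equation}
\label{eq:Positivity}
H_{k_0}+q_0-E\geq c\,(H_{k_0}+1),
\end{equation}
where $k_0=0$ on the plane and $\dist(k_0,\Gamma)\geq c$ on the torus. Moreover, $\lambda_*\geq E+c/2$ in an $H^s$-neighbourhood of $q_0$.
\end{lemma}
\begin{proof}
By \eqref{eq:Bubble} and \eqref{eq:ZSmall},
\begin{equation}
\label{eq:FormBound}
\|(H_k+N^2)^{-1/2}f(H_k+N^2)^{-1/2}\|_{\HS}^2\sim Z_N(f)\lesssim N^{-\vartheta}\|f\|^2_{H^s}.
\end{equation}
Hence $H_k+q_0$ is defined as a form sum, and $H_k+q_0\geq\frac12(H_k-N^2)$ for some $N=N(\K,s,R)$. Choose $k_1$ with $H_{k_1}+q_0-E\geq\varepsilon/2$. A convex combination of these two inequalities gives $H_{k_1}+q_0-E\geq c_1(H_{k_1}+1)$.

On the plane the operators $H_k+q_0$ are unitarily equivalent, so we can take $k_0=k_1=0$. On the torus we use that $\pm(H_k-H_{k_1})\leq2|k-k_1|(H_{k_1}+1)$ for $|k-k_1|\leq1$. Thus the inequality persists, with constant $c_1/2$, in a disc of radius $\sim c_1$ around $k_1$. This disc contains a point $k_0$ with $\dist(k_0,\Gamma)\gtrsim c_1$. The last claim follows from \eqref{eq:Positivity} and \eqref{eq:FormBound} with $N=1$.
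\end{proof}

To write \eqref{eq:NV} in Fourier variables, let $\beta(\xi)=\bar\xi/\xi$ and $\beta(0)=0$. For $\zeta\in\C^2$ put $\zeta^\pm=\zeta_1\pm i\zeta_2$ and
\begin{equation*}
b_\xi(\zeta)=\beta(\xi)\zeta^-+\overline{\beta(\xi)}\zeta^+,\qquad\omega(\xi)=\xi^3+\bar\xi^3-3Eb_\xi(\xi).
\end{equation*}
Note that $b_\xi(\zeta)$ is linear in $\zeta$ and even in $\xi$. Since $\hat w=-3\beta\hat q$, the equation reads $\partial_tq=\mathcal Lq+\mathcal N(q)$ with
\begin{equation}
\label{eq:FourierNV}
\widehat{\mathcal Lq}=-i\omega\hat q,\qquad\widehat{\mathcal N(q)}(\xi)=-3i\int_\Gamma b_\eta(\xi)\hat q(\eta)\hat q(\xi-\eta)d\eta.
\end{equation}

\begin{lemma}
\label{lem:LWP}
For $s>2$, \eqref{eq:NV} is locally well-posed in $H^s(\K)$, with uniqueness in $C_tH^s$ and existence time depending only on $\|q_0\|_{H^s}$. If $q_0\in\mathcal S$, then $q\in C^1(I;\mathcal A)$ on the whole interval of existence $I$.
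\end{lemma}
\begin{proof}
Let $\xi_1+\xi_2+\xi_3=0$ with $\xi_j\in\Gamma$. Up to a constant, the symmetrized symbol of $\mathcal N$ is $n(\xi_1,\xi_2)=b_{\xi_1}(\xi_3)+b_{\xi_2}(\xi_3)$. From $|\beta(\xi_2)-\beta(\xi_3)||\xi_3|\lesssim|\xi_1|$ we get
\begin{equation*}
|n(\xi_1,\xi_2)|\lesssim|\xi_3|,\qquad|n(\xi_1,\xi_2)+n(\xi_1,\xi_3)|\lesssim|\xi_1|.
\end{equation*}
So for $r\geq0$ and $|\xi_1|\leq|\xi_2|\leq|\xi_3|$, the symmetrization of $n(\xi_1,\xi_2)\langle\xi_3\rangle^{2r}$ in the three variables is $O(|\xi_1|\langle\xi_2\rangle^r\langle\xi_3\rangle^r)$. As $\omega$ is real, Young's inequality gives for real solutions
\begin{align*}
\big|\tfrac d{dt}\|q\|_{H^r}^2\big|&\lesssim_r\|\xi\hat q\|_{L^1}\|q\|_{H^r}^2,\\
\big|\tfrac d{dt}\|q_1-q_2\|_{L^2}^2\big|&\lesssim\big(\|\xi\hat q_1\|_{L^1}+\|\xi\hat q_2\|_{L^1}\big)\|q_1-q_2\|_{L^2}^2.
\end{align*}
The same holds for the equation truncated with $P_{\leq N}$, and $\|\xi\hat q\|_{L^1}\lesssim\|q\|_{H^s}$. These are the two estimates required by the standard energy method (see \cite{IT}), which gives well-posedness and persistence of regularity. If $q\in C(I;H^\infty)$, then $\mathcal N(q)\in C(I;\mathcal A)$ by Cauchy--Schwarz. The last claim now follows from Duhamel's formula.
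\end{proof}

\section{The perturbation determinant}
\label{sec:Det}
In this section and the next, $q$ is a solution as in Theorem \ref{thm:APriori}. On the plane we have $E<0$, and we rescale by \eqref{eq:Scaling}. On the torus we replace $q$ with $q-E$. Hence we may assume that
\begin{equation*}
E=-1\ \text{ on the plane},\qquad E=0\ \text{ on the torus}.
\end{equation*}
Fix $c$ and $k_0$ by Lemma \ref{lem:Positivity}, and let $\Gamma_0=k_0+\Gamma$. On the torus, $|\nu|\sim\langle\nu\rangle$ for $\nu\in\Gamma_0$. Implicit constants may depend on $\K,E,s,R,\varepsilon$, but never on $t$, on the frequency scale $N$, or on the order $l$ of a term.

For $\kappa\in\Gamma$ with $|\kappa|\geq2$ define the complex quasimomentum
\begin{equation*}
k(\kappa)=\tfrac12(\kappa_1,\kappa_2)+\tfrac{i\gamma}2(\kappa_2,-\kappa_1)\in\C^2,\qquad\gamma=(1-4E/|\kappa|^2)^{1/2}\geq1,
\end{equation*}
and put $k(0)=0$. Let $\sigma_\kappa(\nu)=(\nu+k(\kappa))\cdot(\nu+k(\kappa))-E$. Then $\sigma_0(\nu)\sim\langle\nu\rangle^2$ on $\Gamma_0$, and for $\kappa\neq0$
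\begin{equation}
\label{eq:Sigma}
\sigma_\kappa(\nu)=\operatorname{Re}\big(\bar\nu(\nu+\kappa)\big)+i\gamma\operatorname{Im}\big(\bar\nu(\nu+\kappa)\big).
\end{equation}
In particular,
\begin{equation}
\label{eq:Rho}
\frac1{|\sigma_\kappa(\nu)|}\leq\rho_\kappa(\nu):=\frac1{|\nu||\nu+\kappa|}\leq\frac1{|\kappa|}\Big(\frac1{|\nu|}+\frac1{|\nu+\kappa|}\Big).
\end{equation}
Let $A_\kappa(f)$ and, for $\kappa\ne0$, its majorant $B_\kappa(f)$ be the operators on $L^2(\Gamma_0)$ with kernels
\begin{equation*}
\sigma_\kappa(\nu)^{-1/2}\hat f(\nu-\nu')\sigma_\kappa(\nu')^{-1/2}\quad\text{and}\quad\rho_\kappa(\nu)^{1/2}|\hat f(\nu-\nu')|\rho_\kappa(\nu')^{1/2},
\end{equation*}
where we take principal square roots. We interpret \eqref{eq:IntroDet} at $k=k_0+k(\kappa)$ as $\det_2(1+A_\kappa(q))$. If $\|A_\kappa(q)\|<1$, we set
\begin{equation}
\label{eq:Alpha}
\alpha(\kappa;q)=\sum_{l\geq2}\frac{(-1)^l}l\tr A_\kappa(q)^l.
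\end{equation}

\begin{lemma}
\label{lem:Bounds}
We have $\|A_0(f)\|_{\HS}^2\sim Z_1(f)$. For $2\leq N\leq|\kappa|\leq2N$, we have
\begin{equation}
\label{eq:OpBound}
\|A_\kappa(f)\|^2\leq\|B_\kappa(f)\|^2\lesssim Z_N(f),
\end{equation}
and $\|B_\kappa(f)\|^2_{\HS}=\int_\Gamma W_\kappa|\hat f|^2d\xi$, where
\begin{equation}
\label{eq:W}
W_\kappa(\xi)\lesssim\frac1{r^2}\sum_{\eta\in\{\xi,\,\kappa,\,\xi+\kappa,\,\xi-\kappa\}}\log\Big(2+\frac r{[\eta]}\Big),\qquad r=|\xi|+|\kappa|.
\end{equation}
In particular, $A_\kappa:\mathcal A\to\HS$ is continuous.
\end{lemma}
\begin{proof}
The first claim is \eqref{eq:Bubble}. Next,
\begin{equation*}
W_\kappa(\xi)=\int_{\Gamma_0}\frac{d\nu}{|\nu||\nu+\kappa||\nu+\xi||\nu+\xi+\kappa|}.
\end{equation*}
Both sides of \eqref{eq:W} are symmetric in $\xi$ and $\kappa$, so let $|\xi|\leq|\kappa|$. The region $|\nu|\geq2r$ contributes $O(r^{-2})$. In the remaining region we apply \eqref{eq:Rho} twice and use
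\begin{equation*}
\int_{\Gamma_0\cap\{|\nu|\leq3r\}}\frac{d\nu}{|\nu||\nu+\eta|}\lesssim\log\Big(2+\frac r{[\eta]}\Big),\qquad\eta\in\Gamma.
\end{equation*}
This proves \eqref{eq:W}.

For $|\xi|>4N$, \eqref{eq:W} gives $W_\kappa(\xi)\lesssim|\xi|^{-2}\log(2+|\xi|/N)$. Hence \eqref{eq:OpBound} holds for $P_{>4N}f$. For $a,a'\in\{0,\kappa\}$, Plancherel's theorem, H\"older's inequality, and the embedding $\dot H^{1/2}\hookrightarrow L^4$ (on the torus, $H^{1/2}\hookrightarrow L^4$) yield
\begin{equation*}
\iint_{\Gamma_0^2}\frac{|g(\nu)|\,|\hat f(\nu-\nu')|\,|h(\nu')|}{|\nu+a|^{1/2}|\nu'+a'|^{1/2}}d\nu d\nu'\lesssim\|f\|_{L^2}\|g\|_{L^2}\|h\|_{L^2}.
\end{equation*}
By \eqref{eq:Rho}, we conclude that $\|B_\kappa(P_{\leq4N}f)\|^2\lesssim N^{-2}\|P_{\leq4N}f\|_{L^2}^2\lesssim Z_N(f)$.
\end{proof}

As in \cite{KVZ,KS}, conservation comes from a cancellation between consecutive terms of the series. Analyticity then removes the need for convergence.

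\begin{proposition}
\label{prop:Conservation}
Let $\kappa\in\Gamma$ with $\kappa=0$ or $|\kappa|\geq2$. Then
\begin{equation*}
\frac d{dt}{\det}_2\big(1+A_\kappa(q(t))\big)=0.
\end{equation*}
\end{proposition}
\begin{proof}
Fix $t$ and write $A=A_\kappa(q)$, $A_{\mathcal L}=A_\kappa(\mathcal Lq)$, and $A_{\mathcal N}=A_\kappa(\mathcal N(q))$. By Lemmas \ref{lem:LWP} and \ref{lem:Bounds}, $A$ is differentiable in $\HS$ with derivative $A_{\mathcal L}+A_{\mathcal N}$. We claim that
\begin{equation}
\label{eq:Telescope}
\tr(A_{\mathcal L}A)=0,\qquad\tr(A_{\mathcal L}A^{l-1})=\tr(A_{\mathcal N}A^{l-2})\quad(l\geq3).
\end{equation}
With indices modulo $l$ and $\xi_j=\nu_{j+1}-\nu_j$, cyclic symmetry gives
\begin{equation}
\label{eq:Cyclic}
l\tr(A_{\mathcal L}A^{l-1})=-i\int_{\Gamma_0^l}\Big(\sum_{j=1}^l\omega(\xi_j)\Big)\prod_{j=1}^l\frac{\hat q(\xi_j)}{\sigma_\kappa(\nu_j)}\,d\nu_1\cdots d\nu_l.
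\end{equation}
For $l=2$ this vanishes because $\omega$ is odd.

Let $l\geq3$. Put $\zeta_j=\nu_j+k(\kappa)$, so that $\sigma_\kappa(\nu_j)=\zeta_j^+\zeta_j^--E$. Since $\zeta^+_{j+1}-\zeta^+_j=\xi_j$ and $\zeta^-_{j+1}-\zeta^-_j=\bar\xi_j$, we have
\begin{equation*}
\sigma_\kappa(\nu_{j+1})b_{\xi_j}(\zeta_j)-\sigma_\kappa(\nu_j)b_{\xi_j}(\zeta_{j+1})=\xi_j\zeta_j^+\zeta_{j+1}^++\bar\xi_j\zeta_j^-\zeta_{j+1}^-+Eb_{\xi_j}(\xi_j).
\end{equation*}
Moreover, $\xi_j^3+3\xi_j\zeta_j^+\zeta^+_{j+1}=(\zeta_{j+1}^+)^3-(\zeta_j^+)^3$ sums to zero over $j$, and likewise for $\bar\xi_j$ and $\zeta_j^-$. Therefore,
\begin{equation}
\label{eq:OmegaSum}
\sum_{j}\omega(\xi_j)=3\sum_j\sigma_\kappa(\nu_j)\big[b_{\xi_j}(\zeta_{j+1})-b_{\xi_{j-1}}(\zeta_{j-1})\big].
\end{equation}

Insert \eqref{eq:OmegaSum} into \eqref{eq:Cyclic}. We check that each of the $2l$ resulting integrals converges absolutely. In the $j$th pair the denominator $\sigma_\kappa(\nu_j)$ cancels. Taking absolute values and integrating in $\nu_j$ leaves a cyclic integral of $l-1\geq2$ kernels, one of them formed with $|\hat q|*|\hat q|$, and a weight $O_\kappa(\langle\nu_{j\pm1}\rangle)$. We share this weight equally between the two adjacent kernels. They remain square integrable, because
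\begin{equation*}
\int_{\Gamma_0}\frac{\langle\nu\rangle\,d\nu}{|\sigma_\kappa(\nu)\sigma_\kappa(\nu+\xi)|}\lesssim_\kappa\langle\xi\rangle\Big(1+\int_{\Gamma_0}\frac{d\nu}{|\sigma_\kappa(\nu)\sigma_\kappa(\nu+\xi)|}\Big).
\end{equation*}

In the integral containing $b_{\xi_{j-1}}(\zeta_{j-1})$ we substitute $\nu_j\mapsto\nu_{j-1}+\nu_{j+1}-\nu_j$, which exchanges $\xi_{j-1}$ and $\xi_j$. This turns the bracket in \eqref{eq:OmegaSum} into $b_{\xi_j}(\nu_{j+1}-\nu_{j-1})$. By \eqref{eq:FourierNV}, the $\nu_j$-integral together with the factor $-3i$ equals $\widehat{\mathcal N(q)}(\nu_{j+1}-\nu_{j-1})$. So every $j$ contributes $\tr(A_{\mathcal N}A^{l-2})$, and \eqref{eq:Telescope} follows.

Finally, consider the entire function
\begin{equation*}
F(z)=\frac d{d\tau}\Big|_{\tau=0}{\det}_2\big(1+zA+\tau(zA_{\mathcal L}+z^2A_{\mathcal N})\big).
\end{equation*}
For small $z$, \eqref{eq:Series} and \eqref{eq:Telescope} give
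\begin{equation*}
F(z)=-{\det}_2(1+zA)\sum_{l\geq2}(-1)^l\big[z^l\tr(A_{\mathcal L}A^{l-1})+z^{l+1}\tr(A_{\mathcal N}A^{l-1})\big]=0.
\end{equation*}
Hence $F(1)=0$, which is the assertion.
\end{proof}

The case $\kappa=0$ already gives a bound for large data.

\begin{corollary}
\label{cor:Log}
We have
\begin{equation*}
\sup_{t\in I}Z_1(q(t))=\sup_{t\in I}\int_\Gamma\frac{\log(2+|\xi|)}{\langle\xi\rangle^2}|\hat q(t,\xi)|^2d\xi\lesssim1.
\end{equation*}
\end{corollary}
\begin{proof}
The operator $A(t)=A_0(q(t))$ is self-adjoint. Since $\sigma_0(\nu)\leq|\nu|^2+1$, \eqref{eq:Positivity} implies $1+A(0)\geq c$. The determinant is constant and nonzero, so $-1$ is never an eigenvalue of $A(t)$. By continuity, all eigenvalues $a_j(t)$ stay in $(-1,\infty)$. For $a>-1$,
\begin{equation*}
\frac{a^2}{2(1+|a|)}\leq a-\log(1+a)=\int_0^a\frac{y\,dy}{1+y}\leq\frac{a^2}{2\min(1,1+a)}.
\end{equation*}
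Summing over the eigenvalues, we obtain
\begin{equation*}
\frac{\|A(t)\|_{\HS}^2}{2(1+\|A(t)\|_{\HS})}\leq-\log{\det}_2(1+A(t))=-\log{\det}_2(1+A(0))\leq\frac{\|A(0)\|_{\HS}^2}{2c}.
\end{equation*}
Lemma \ref{lem:Bounds} and \eqref{eq:ZSmall} finish the proof.
\end{proof}

\section{Control of Sobolev norms in the subcritical range}
\label{sec:Sobolev}
Fix a radial $\chi\in C_c^\infty(\{1<|\kappa|<2\})$ with $\chi\geq0$ and $\int_{\R^2}\chi=1$, and let $\chi_N=N^{-2}\chi(\cdot/N)$. Throughout, $N\geq2$ is large compared to the mesh of $\Gamma$, so that $\int_\Gamma\chi_N\sim1$. We study the average
\begin{equation*}
\alpha_N(f)=\int_\Gamma\chi_N(\kappa)\alpha(\kappa;f)d\kappa.
\end{equation*}
Its leading part will be
\begin{equation*}
Y_N(f)=\int_\Gamma y_N|\hat f|^2d\xi,\qquad y_N(\xi)=\frac{2\pi}{|\xi|^2}\int_{\R^2}\chi_N(\kappa)\log_+\frac{|\xi|}{|\kappa|}\,d\kappa.
\end{equation*}
Observe that
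\begin{equation}
\label{eq:yN}
\frac{2\pi}{|\xi|^2}\log_+\frac{|\xi|}{2N}\leq y_N(\xi)\leq\frac{2\pi}{|\xi|^2}\log_+\frac{|\xi|}N.
\end{equation}

For $l\geq2$ and $\eta=(\eta_1,\dots,\eta_l)\in\Gamma^l$ with $\eta_1=\eta_{l+1}=0$, define
\begin{equation*}
m(\kappa;\eta)=\int_{\Gamma_0}\prod_{j=1}^l\frac1{\sigma_\kappa(\nu+\eta_j)}\,d\nu,\qquad M(\eta)=\int_\Gamma\chi_N(\kappa)m(\kappa;\eta)d\kappa.
\end{equation*}
Let $M^*(\eta)$ be the same expression with $\rho_\kappa$ in place of $1/\sigma_\kappa$. For $f\in\mathcal A$,
\begin{equation}
\label{eq:AveragedTrace}
\int_\Gamma\chi_N(\kappa)\tr A_\kappa(f)^ld\kappa=\int_{\Gamma^{l-1}}M(\eta)\prod_{j=1}^l\hat f(\eta_{j+1}-\eta_j)\,d\eta_2\cdots d\eta_l.
\end{equation}
The same identity holds with $B_\kappa$, $M^*$, and $|\hat f|$. That version is finite by Lemma \ref{lem:Bounds}, which justifies the use of Fubini's theorem.

\begin{lemma}
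\label{lem:Multiplier}
The following holds for almost every $\eta$ and $\xi$.
\begin{itemize}
\item[(a)] Let $\max_j|\eta_j|\leq N/8$. On the plane, $M(\eta)=0$. On the torus, we have $|M(\eta)|\lesssim_n48^{2l}N^{-n}M^*(\eta)$ for every $n\in\N$.
\item[(b)] Let $l=2$ and $|\xi|>N/8$. Then
\begin{equation*}
|M(0,\xi)-2y_N(\xi)|\lesssim N^{-1}|\xi|^{-2}\log(2+|\xi|/N).
\end{equation*}
\end{itemize}
\end{lemma}
We prove the lemma separately in the two geometries.

\subsection{The plane case}
Let $v(\varphi)=(\cos\varphi,\sin\varphi)$ for $\varphi\in\C$, and write $|\kappa|=2\sinh u_0$. Then $\operatorname{Im}k(\kappa)=\cosh(u_0)v(\theta)$ with $\theta=\arg\kappa-\pi/2$. We may assume that the $\eta_j$ are distinct. Write $\eta_j=g_jv(\theta)+h_jv'(\theta)$, and discard the finitely many $\theta$ for which two of the $g_j$ agree. After a translation of $\nu$,
\begin{equation*}
m(\kappa;\eta)=\iint_{\R^2}\prod_{j=1}^l\frac{1}{(g+g_j+i\cosh u_0)^2+(h+h_j)^2+1}\,dg\,dh.
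\end{equation*}
The integral converges absolutely, as different factors are singular at different points.

We integrate in $g$ by residues. Put $h+h_j=\sinh u$. The $j$th factor has a pole in the upper half-plane precisely if $|u|>u_0$. This pole is simple, no other factor shares it, and the residue of the factor is $(2i\cosh u)^{-1}$. At the pole, the complex frequency in the $j$th factor is
\begin{equation*}
i\cosh(u)v(\theta)+\sinh(u)v'(\theta)=iv(\theta-iu).
\end{equation*}
Since $dh=\cosh u\,du$, we arrive at
\begin{equation}
\label{eq:Residues}
m(\kappa;\eta)=\pi\sum_{j=1}^l\int_{|u|>u_0}F_j(\theta-iu)\,du,
\end{equation}
where
\begin{equation*}
F_j(\varphi)=\prod_{j'\neq j}\frac1{|\eta_{j'}-\eta_j|^2+2iv(\varphi)\cdot(\eta_{j'}-\eta_j)}.
\end{equation*}
The function $F_j$ is meromorphic and $2\pi$-periodic, and it decays exponentially as $|\operatorname{Im}\varphi|\to\infty$. Its poles lie on the lines $2|\sinh\operatorname{Im}\varphi|=|\eta_{j'}-\eta_j|$. By Cauchy's theorem, the mean of $F_j(\theta-iu)$ over $\theta$ is locally constant in $u$ off these lines, and it is zero beyond the outermost ones. In case (a) we have $|\eta_{j'}-\eta_j|\leq N/4<2\sinh u_0$. So the means of $m(\cdot\,;\eta)$ over circles vanish, and $M(\eta)=0$.

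In case (b) the poles of $F_j$ are simple, hence locally integrable in $(\theta,u)$. For $2|\sinh u|<|\xi|$ the mean of $F_j$ equals its value at $u=0$, which is $|\xi|^{-1}(|\xi|^2+4)^{-1/2}$. By \eqref{eq:Residues}, the circular mean of $m(\kappa;0,\xi)$ is
\begin{equation*}
\frac{4\pi\big(\operatorname{arsinh}\frac{|\xi|}2-\operatorname{arsinh}\frac{|\kappa|}2\big)_+}{|\xi|\sqrt{|\xi|^2+4}}=\big(1+O(N^{-2})\big)\frac{4\pi}{|\xi|^2}\log_+\frac{|\xi|}{|\kappa|}.
\end{equation*}
This proves Lemma \ref{lem:Multiplier} on the plane.

\subsection{The torus case}
Now $\sigma_\kappa(\nu)=\bar\nu(\nu+\kappa)$ by \eqref{eq:Sigma}. With $P(z)=\prod_j(z+\eta_j)^{-1}$ we have $M(\eta)=\mathcal B(P,P)$ for the Hermitian form
\begin{equation*}
\mathcal B(F,G)=\int_\Gamma\int_{\Gamma_0}\chi_N(\kappa)\overline{F(\nu)}G(\nu+\kappa)\,d\nu\,d\kappa.
\end{equation*}

For (a), fix $\phi\in C_c^\infty(\{|z|<1/2\};[0,1])$ with $\phi=1$ for $|z|\leq1/4$. Split $P=P_0+Q$, where $P_0=\phi(\cdot/N)P$. Cauchy's estimates on discs of radius $|z|/4$ give
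\begin{equation}
\label{eq:QBound}
|\nabla^nQ(z)|\lesssim_nN^{-n}(4/|z|)^l\,1_{\{|z|\geq N/4\}}.
\end{equation}
By Poisson summation, the normalized sum of a function $F$ over a translated lattice in $\R^2$ or $\R^4$ differs from its integral by $O_n(\|\nabla^nF\|_{L^1})$ if $n\geq5$. We consider the three parts of $\mathcal B(P,P)$.

Firstly, $\mathcal B(P_0,P_0)=0$ by the support of $\chi_N$.

Secondly, let $|\nu|<N/2$. The function $\kappa\mapsto Q(\nu+\kappa)$ is holomorphic for $|\kappa|>N$ and vanishes at infinity. Thus $\int_{\R^2}\chi_N(\kappa)Q(\nu+\kappa)d\kappa=0$, and \eqref{eq:QBound} yields
\begin{equation*}
|\mathcal B(P_0,Q)|\lesssim_nN^{-n}(16/N)^l\int_{\Gamma_0\cap\{|\nu|<N/2\}}|P(\nu)|d\nu.
\end{equation*}

Thirdly, $h(\kappa)=\int_{\R^2}\overline{Q(z)}Q(z+\kappa)dz$ tends to zero at infinity, and
\begin{equation*}
\partial\dbar h(\kappa)=-\int_{\R^2}\overline{\dbar Q(z)}\,\dbar Q(z+\kappa)dz=0\qquad\text{for }|\kappa|>N,
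\end{equation*}
because $\dbar Q$ is supported in $\{|z|\leq N/2\}$. The circular means of $h$ in this region have the form $a+b\log|\kappa|$, so they vanish. Hence $\int_{\R^2}\chi_Nh=0$. By \eqref{eq:QBound} and Cauchy--Schwarz,
\begin{equation*}
|\mathcal B(Q,Q)|\lesssim_nN^{2-n}(16/N)^{2l}.
\end{equation*}

On the other hand, $|P(z)|\geq(3N)^{-l}$ for $|z|\leq5N/2$. Therefore,
\begin{equation*}
M^*(\eta)=\mathcal B(|P|,|P|)\gtrsim(3N)^{-l}\int_{\Gamma_0\cap\{|\nu|<N/2\}}|P(\nu)|d\nu\gtrsim N^2(3N)^{-2l},
\end{equation*}
and (a) follows.

For (b), consider the distribution $G(x)=\int_{\Gamma_0}\nu^{-1}e^{ix\cdot\nu}d\nu$. It satisfies
\begin{equation*}
-2i\dbar G=(2\pi)^2\sum_{\lambda\in\Lambda}e^{ik_0\cdot\lambda}\delta_\lambda.
\end{equation*}
So $G$ is meromorphic with simple poles on $\Lambda$, its modulus is $\Lambda$-periodic, and $G(x)=2\pi i/x+O(1)$ near $0$. Since $\xi P(z)=z^{-1}-(z+\xi)^{-1}$, the inverse Fourier transform of $\xi P$ is $(1-e^{-ix\cdot\xi})G$. Let $\Phi(x)=\int_{\R^2}\chi(\kappa)e^{-ix\cdot\kappa}d\kappa$. Parseval's identity and Poisson summation give
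\begin{equation*}
|\xi|^2M(0,\xi)=\int_{\R^2}\Phi(Nx)\,|1-e^{ix\cdot\xi}|^2\,\frac{|G(x)|^2}{(2\pi)^2}\,dx.
\end{equation*}
We compare this with
\begin{equation*}
g(\xi)=\int_{\R^2}\Phi(Nx)\frac{|1-e^{ix\cdot\xi}|^2}{|x|^2}dx.
\end{equation*}
On the period cell centred at $0$ the difference is $O(\int|\Phi(Nx)||x|^{-1}dx)=O(N^{-1})$. On any cell, the integral of $|1-e^{ix\cdot\xi}|^2|G|^2$ is $O(\log(2+|\xi|))$. As $|\Phi(Nx)|\lesssim|Nx|^{-3}$, the other cells contribute $O(N^{-3}\log(2+|\xi|))$ to either integral. Both errors are admissible in (b).

Lastly, $g$ is smooth and radial on $\R^2$, with $g(0)=0$ and $\Delta g=8\pi^2\chi_N$. Hence $g(\xi)=2|\xi|^2y_N(\xi)$. This proves Lemma \ref{lem:Multiplier} on the torus.

\subsection{Conclusion in both cases}
We can now compare $\alpha_N$ with its leading part.

\begin{proposition}
\label{prop:Expansion}
There is $\delta_0>0$ such that the following holds for real $f\in\mathcal A$ with $Z_N(f)\leq\delta_0$. We have $\|A_\kappa(f)\|\leq1/2$ on the support of $\chi_N$, and for every $n\in\N_0$
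\begin{equation}
\label{eq:Expansion}
|\alpha_N(f)-Y_N(f)|\lesssim_n\big(Z_N(f)^{1/2}+N^{-1}\big)Z_{N,n}(f).
\end{equation}
\end{proposition}
\begin{proof}
Let $\mu=\sup_{N\leq|\kappa|\leq2N}\|B_\kappa(f)\|$. By \eqref{eq:OpBound}, $\mu\lesssim Z_N(f)^{1/2}$, and we choose $\delta_0$ such that $\mu\leq48^{-2}/2$. The logarithms in \eqref{eq:W} with $\eta=\xi\pm\kappa$ have bounded averages against $\chi_N$. Thus
\begin{equation}
\label{eq:WAverage}
M^*(0,\xi)=\int_\Gamma\chi_N(\kappa)W_\kappa(\xi)d\kappa\lesssim[\xi]^{-2}\log(2+|\xi|/N).
\end{equation}
If $|\xi|>N/(8l)$, then $N+|\xi|\leq9l|\xi|$. Hence
\begin{equation}
\label{eq:High}
\int_\Gamma\chi_N(\kappa)\|B_\kappa(P_{>N/(8l)}f)\|_{\HS}^2d\kappa\lesssim(9l)^{n+2}Z_{N,n}(f).
\end{equation}
On the torus, \eqref{eq:WAverage} and $N+|\xi|\leq N\langle\xi\rangle$ also give
\begin{equation}
\label{eq:Low}
\int_\Gamma\chi_N(\kappa)\|B_\kappa(f)\|_{\HS}^2d\kappa\lesssim N^{n+2}Z_{N,n}(f).
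\end{equation}

We split the right-hand side of \eqref{eq:AveragedTrace}. The region $\max_j|\eta_j|\leq N/8$ contributes nothing on the plane. On the torus we use Lemma \ref{lem:Multiplier}(a) with $n+3$ in place of $n$, and then \eqref{eq:Low}. This bounds the contribution by
\begin{equation*}
C_n48^{2l}N^{-n-3}\int_\Gamma\chi_N(\kappa)\tr B_\kappa(f)^ld\kappa\lesssim_n48^{2l}\mu^{l-2}N^{-1}Z_{N,n}(f),
\end{equation*}
which sums over $l\geq2$ to $O_n(N^{-1}Z_{N,n}(f))$.

Now let $|\eta_j|>N/8$ for some $j$. For $l=2$, this region contributes $2Y_N(f)+O_n(N^{-1}Z_{N,n}(f))$ by Lemma \ref{lem:Multiplier}(b) and \eqref{eq:yN}. Let $l\geq3$. Since $\eta_1=\eta_{l+1}=0$, one of the increments before $\eta_j$ and one of those after it exceed $N/(8l)$ in modulus. There are at most $l^2$ choices for this pair. We pass to absolute values and estimate these two factors in $\HS$ and the others in operator norm. By \eqref{eq:High}, the contribution is
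\begin{equation*}
\lesssim l^2(9l)^{n+2}\mu^{l-2}Z_{N,n}(f).
\end{equation*}
The sum over $l\geq3$ is $O_n(\mu Z_{N,n}(f))$. In view of \eqref{eq:Alpha}, this proves \eqref{eq:Expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:APriori}]
We first show that there is $N_1$ such that
\begin{equation}
\label{eq:Equicontinuity}
\sup_{t\in I}Z_N(q(t))\lesssim\frac1{\log N}\qquad\text{for }N\geq N_1.
\end{equation}
For $|\xi|\geq4N$, the weight in $Z_N$ is $O(y_N(\xi))$ by \eqref{eq:yN}. For $|\xi|\leq4N$ it is
\begin{equation*}
\lesssim\frac1{N^2}\lesssim\frac1{\log N}\,\frac{\log(2+|\xi|)}{\langle\xi\rangle^2}.
\end{equation*}
Hence Corollary \ref{cor:Log} implies the first of the estimates
\begin{equation}
\label{eq:ZY}
Z_N(q(t))\lesssim Y_N(q(t))+\frac1{\log N},\qquad Y_N(f)\lesssim_nZ_{N,n}(f).
\end{equation}
The second is immediate from \eqref{eq:yN}.

Let $\delta\leq\delta_0$, and let $J\subseteq I$ be an interval containing $0$ on which $Z_N(q(t))\leq\delta$. For $\kappa$ in the support of $\chi_N$, the function $\alpha(\kappa;q(t))$ is continuous on $J$. Its exponential is constant by \eqref{eq:Series} and Proposition \ref{prop:Conservation}. Thus $\alpha_N(q(t))$ is constant on $J$, and \eqref{eq:Expansion} gives
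\begin{equation}
\label{eq:Propagation}
Y_N(q(t))\lesssim_nZ_{N,n}(q_0)+\big(Z_N(q(t))^{1/2}+N^{-1}\big)Z_{N,n}(q(t)),\qquad t\in J.
\end{equation}
Take $n=0$. By \eqref{eq:ZY} and \eqref{eq:ZSmall}, there is $C_1$ independent of $\delta$, $N$, and $J$ with
\begin{equation*}
Z_N(q(t))\leq\frac{C_1}{\log N}+C_1(\delta^{1/2}+N^{-1})Z_N(q(t)),\qquad t\in J.
\end{equation*}
Fix $\delta$ with $C_1\delta^{1/2}\leq1/4$. Then choose $N_1\geq4C_1$ so large that $2C_1/\log N$ and $Z_N(q_0)$ are at most $\delta/2$ for $N\geq N_1$. For such $N$ we get $Z_N(q(t))\leq2C_1/\log N\leq\delta/2$ on $J$. By continuity, the maximal $J$ equals $I$. This proves \eqref{eq:Equicontinuity}, and \eqref{eq:Propagation} holds on all of $I$ for $N\geq N_1$.

Now fix an integer $n>\max(2s,0)$, and let $N_0\geq N_1$ be dyadic. Since $s>-1$, summation over dyadic $N$ gives
\begin{align*}
\sum_{N\geq1}N^{2s+2}Z_{N,n}(f)&\lesssim\|f\|_{H^s}^2,\\
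\sum_{N\geq N_0}N^{2s+2}Y_N(f)&\gtrsim\|P_{>4N_0}f\|_{H^s}^2,
\end{align*}
with constants independent of $N_0$. Corollary \ref{cor:Log} gives $\|P_{\leq4N_0}q(t)\|_{H^s}^2\lesssim N_0^{2s+2}$. We multiply \eqref{eq:Propagation} by $N^{2s+2}$, sum over $N\geq N_0$, and use \eqref{eq:Equicontinuity}:
\begin{equation*}
\|q(t)\|_{H^s}^2\lesssim N_0^{2s+2}+\|q_0\|_{H^s}^2+(\log N_0)^{-1/2}\|q(t)\|_{H^s}^2.
\end{equation*}
For large $N_0$ the last term can be absorbed, and the theorem follows.
\end{proof}

\section{Global solutions and blow-up}
\label{sec:Global}
\begin{proof}[Proof of Theorem \ref{thm:Global}]
In each setting, \eqref{eq:NV} is locally well-posed in $H^s$ with an existence time that is uniform on bounded sets. In (i) this is Lemma \ref{lem:LWP}. In (ii), where necessarily $E<0$, it is the main result of \cite{KM1}. In (iii) it is the periodic result of \cite{AG}, whose equation is obtained from \eqref{eq:NV} by multiplying $q$ and $t$ by constants. In \cite{KM1,AG} uniqueness holds in Fourier restriction spaces. These contain the smooth solutions of Lemma \ref{lem:LWP} locally in time, so the notions of solution agree for data in $\mathcal S$.

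The set $\{\lambda_*>E\}$ is open by Lemma \ref{lem:Positivity}. For data in $\mathcal S$ from this set, Lemma \ref{lem:LWP} and Theorem \ref{thm:APriori} with $s=3$ give a global smooth solution.

Given a general $q_0$ with $\lambda_*(q_0)>E$, choose real $q_{0,j}\in\mathcal S$, with mean zero in case (iii), converging to $q_0$ in $H^s$. By Lemma \ref{lem:Positivity}, they satisfy the hypotheses of Theorem \ref{thm:APriori} with the same $R$ and $\varepsilon$ for large $j$. So the corresponding solutions are bounded in $H^s$ by one constant $C$ for all times. By continuous dependence, $\|q(t)\|_{H^s}\leq C$ as long as the solution with datum $q_0$ exists. The local theory can therefore be iterated with a fixed time step. This gives global existence and continuity of the solution map into $C([-T,T];H^s)$ for every $T>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BlowUp}]
Let $V=U-48t$, which is positive for $t<T$, and let $\psi=\log V$. Then $q=-8\partial\dbar\psi$ and $w=24\partial^2\psi$. For $E=4/3$, equation \eqref{eq:NV} becomes
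\begin{equation}
\label{eq:Potential}
\partial\dbar\,\partial_t\psi=8(\partial S+\dbar\bar S),\qquad S=\partial^3\dbar\psi+6\,\partial\dbar\psi\,\partial^2\psi+\partial^2\psi.
\end{equation}
Expanding the derivatives of the logarithm and using $\partial\dbar U=-U$, we find
\begin{align*}
V^2S&=V\partial^3\dbar V-\dbar V\partial^3V-3\partial V\partial^2\dbar V+3\partial^2V\partial\dbar V+V\partial^2V-(\partial V)^2\\
&=-\dbar U\partial^3U+2(\partial U)^2-3U\partial^2U.
\end{align*}
View $e_1,e_2,e_3$ as the cube roots of unity, and let $c_j=\cos(2e_j\cdot x)$ and $s_j=\sin(2e_j\cdot x)$. Then
\begin{equation*}
\partial U=\sum\bar e_jc_j,\quad\dbar U=\sum e_jc_j,\quad\partial^2U=-\sum e_js_j,\quad\partial^3U=-\sum c_j.
\end{equation*}
The diagonal terms in $V^2S$ add up to $3\sum e_j(c_j^2+s_j^2)=0$. If $\{j,k,l\}=\{1,2,3\}$, then $e_j+e_k=-e_l$ and $\bar e_j\bar e_k=e_l$. So the pair $\{j,k\}$ contributes
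\begin{equation*}
-e_lc_jc_k+4e_lc_jc_k-3e_ls_js_k=3e_lc_l.
\end{equation*}
Hence $S=3V^{-2}\dbar U=-3\dbar(1/V)$. Both sides of \eqref{eq:Potential} thus equal $-48\,\partial\dbar(1/V)$, and $q$ is a solution.

At a point $x_0$ where $U$ attains its negative minimum, $q(t,x_0)=8U(x_0)/V(t,x_0)$ tends to $-\infty$ as $t\uparrow T$. As $t\to-\infty$, we have $q(t)=-2\Delta\log(1+U/(48|t|))\to0$ in $C^\infty$. Consequently,
\begin{equation*}
\lambda_*(q(t))\to\lambda_*(0)=\max_{k\in\R^2}\dist(k,\Gamma)^2=\frac43,
\end{equation*}
since $\Gamma$ is the triangular lattice of side length $2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} J.~Adams and A.~Gr\"unrock, \emph{Low regularity local well-posedness for the zero energy Novikov--Veselov equation}, SIAM J. Math. Anal. \textbf{55} (2023).

\bibitem{Ang} Y.~Angelopoulos, \emph{Well-posedness and ill-posedness results for the Novikov--Veselov equation}, Commun. Pure Appl. Anal. \textbf{15} (2016).

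\bibitem{CMMPSS} R.~Croke, J.~L. Mueller, M.~Music, P.~Perry, S.~Siltanen, and A.~Stahel, \emph{The Novikov--Veselov equation: theory and computation}, Contemp. Math. \textbf{635} (2015).

\bibitem{Fad} L.~D. Faddeev, \emph{Increasing solutions of the Schr\"odinger equation}, Dokl. Akad. Nauk SSSR \textbf{165} (1965).

\bibitem{FKT} J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz, \emph{Riemann surfaces of infinite genus}, CRM Monograph Series 20, Amer. Math. Soc., 2003.

\bibitem{Gri} P.~G. Grinevich, \emph{Scattering transformation at fixed non-zero energy for the two-dimensional Schr\"odinger operator with potential decaying at infinity}, Russian Math. Surveys \textbf{55} (2000).

\bibitem{GN} P.~G. Grinevich and S.~P. Novikov, \emph{Two-dimensional ``inverse scattering problem'' for negative energies and generalized-analytic functions. I. Energies below the ground state}, Funct. Anal. Appl. \textbf{22} (1988).

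\bibitem{HT} B.~Haberman and D.~Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. \textbf{162} (2013).

\bibitem{HST} S.~Herr, R.~Schippa, and N.~Tzvetkov, \emph{The Cauchy problem for the periodic Kadomtsev--Petviashvili--II equation below $L^2$}, arXiv:2407.12222.

\bibitem{IT} M.~Ifrim and D.~Tataru, \emph{Local well-posedness for quasi-linear problems: a primer}, Bull. Amer. Math. Soc. \textbf{60} (2023).

\bibitem{KM1} A.~Kazeykina and C.~Mu\~noz, \emph{Dispersive estimates for rational symbols and local well-posedness of the nonzero energy NV equation}, J. Funct. Anal. \textbf{270} (2016).

\bibitem{KM2} A.~Kazeykina and C.~Mu\~noz, \emph{Dispersive estimates for rational symbols and local well-posedness of the nonzero energy NV equation. II}, J. Differential Equations \textbf{264} (2018).

\bibitem{KVZ} R.~Killip, M.~Vi\c{s}an, and X.~Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. \textbf{28} (2018).

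\bibitem{KS} F.~Klaus and R.~Schippa, \emph{A priori estimates for the derivative nonlinear Schr\"odinger equation}, Funkcial. Ekvac. \textbf{65} (2022).

\bibitem{KT} H.~Koch and D.~Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. \textbf{167} (2018).

\bibitem{Kri} I.~M. Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys \textbf{44} (1989).

\bibitem{Man} S.~V. Manakov, \emph{The method of the inverse scattering problem, and two-dimensional evolution equations}, Uspekhi Mat. Nauk \textbf{31} (1976).

\bibitem{MP} M.~Music and P.~Perry, \emph{Global solutions for the zero-energy Novikov--Veselov equation by inverse scattering}, Nonlinearity \textbf{31} (2018).

\bibitem{NPT} A.~Nachman, P.~Perry, and D.~Tataru, \emph{Large data global well-posedness for the modified Novikov--Veselov system}, preprint, 2025.

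\bibitem{Nov} R.~G. Novikov, \emph{The inverse scattering problem on a fixed energy level for the two-dimensional Schr\"odinger operator}, J. Funct. Anal. \textbf{103} (1992).

\bibitem{Perry} P.~Perry, \emph{Miura maps and inverse scattering for the Novikov--Veselov equation}, Anal. PDE \textbf{7} (2014).

\bibitem{Simon} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{TT} I.~A. Taimanov and S.~P. Tsarev, \emph{Blowing up solutions of the Novikov--Veselov equation}, Dokl. Math. \textbf{77} (2008).

\bibitem{VN} A.~P. Veselov and S.~P. Novikov, \emph{Finite-zone, two-dimensional, potential Schr\"odinger operators. Explicit formulas and evolution equations}, Soviet Math. Dokl. \textbf{30} (1984).

\end{thebibliography}
\end{document}
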